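# Fermat curves and the stable cohomology ring of the mapping class group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that, for every prime $p$, the mod $p$ homology of the stable mapping class group is generated by finite group actions on surfaces. If homology operations are allowed, the Fermat curve of degree $p$ and its quotients suffice. This gives a test for the divisibility by $p$ of any stable characteristic class, and it determines the mod $p$ cohomology ring. We also find the torsion free quotient of the integral cohomology ring, with its Hopf algebra structure at the prime 2.

**Keywords.** Mapping class group, surface bundles, finite group actions, Dyer–Lashof operations.

**MR classification.** 57R20, 55P47, 55S12.

## 1. Introduction and results

Let $\Gamma_g$ be the mapping class group of a closed oriented surface of genus $g$, and let $\Gamma_\infty$ be the stable mapping class group. By theorems of Harer [H] and Ivanov [I], $H_i(B\Gamma_g)\cong H_i(B\Gamma_\infty)$ once $g$ is large compared with $i$. Gluing surfaces makes $H_*(B\Gamma_\infty)$ a ring. This product comes from an infinite loop structure [T], and Madsen and Weiss [MW] proved that the Madsen–Tillmann map
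$$
\alpha:\mathbb Z\times B\Gamma_\infty^+\longrightarrow \Omega^\infty\mathbb{CP}^\infty_{-1}
$$
is an equivalence. In particular the rational cohomology is polynomial on the Miller–Morita–Mumford classes $\kappa_i$.

The mod $p$ homology is much larger. Galatius [G] calculated it, as a ring, with the Eilenberg–Moore spectral sequence. That calculation does not say which surface bundles carry the classes, and for odd $p$ it leaves the cup product undetermined.

Some classes have long been known to come from periodic diffeomorphisms, cf. [GM], [AKU]. For odd $p$, Madsen and Tillmann [MT] used cyclic branched covers to account for all but one of the $p-1$ Adams summands of $\mathbb{CP}^\infty_{-1}$. The last summand and the prime 2 are where the $\kappa_i$ become divisible, as Galatius, Madsen and Tillmann showed in [GMT]. Our main result is that finite groups account for everything.

**Theorem 1.1.** *For every prime $p$, the ring $H_*(B\Gamma_\infty;\mathbb F_p)$ is generated by the images of the maps*
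$$
H_i(BV;\mathbb F_p)\longrightarrow H_i(B\Gamma_g;\mathbb F_p)\cong H_i(B\Gamma_\infty;\mathbb F_p),
$$
*where $g$ is in the stable range for $i$ and $V\subset\Gamma_g$ is an elementary abelian $p$-subgroup.*

With the infinite loop structure, a single curve is enough. Write $C=\mathbb Z/p$. The group $A=C\times C$ acts by roots of unity on the Fermat curve
$$
\Phi=\{x^p+y^p+z^p=0\}\subset\mathbb{CP}^2 .
$$
For each subgroup $K\subset A$, the action of $A/K$ on $\Phi/K$ gives a surface bundle over $B(A/K)$, and hence a map from $B(A/K)$ to $\Omega^\infty\mathbb{CP}^\infty_{-1}$.

**Theorem 1.2.** *The resulting map of infinite loop spaces*
$$
\Omega^\infty S^\infty\Big(\bigsqcup_{K\subset A}B(A/K)\Big)_+\longrightarrow \mathbb Z\times B\Gamma_\infty^+
$$
*is surjective in mod $p$ homology.*

For $p=2$ the Fermat curve is a conic. Thus $\Omega^\infty S^\infty BSO(3)_+\to\mathbb Z\times B\Gamma^+_\infty$ is surjective in mod 2 homology: all of the stable mod 2 homology is generated in genus zero.

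Through the Pontryagin–Thom construction, a stable class can be evaluated on any bundle of closed oriented surfaces, connected or not. By a *$V$-surface* we mean a closed oriented surface with an orientation preserving action of $V$. The surface may be disconnected and the action need not be effective.

**Corollary 1.3.** *A class of positive degree in $H^*(B\Gamma_\infty;\mathbb F_p)$ is zero if and only if it vanishes on $EV\times_V\Sigma\to BV$ for all elementary abelian $p$-groups $V$ and all $V$-surfaces $\Sigma$. An integral class of positive degree is divisible by $p$ if and only if it vanishes on these bundles.*

For the individual classes $\kappa_i$, divisibility by $p$ was decided in [GMT, Theorem 1.2]. Corollary 1.3 embeds the whole cohomology ring, with its Steenrod operations, in a product of rings $H^*(BV;\mathbb F_p)$. This determines its structure. Put
$$
\Delta_s=\prod_{i=0}^{s-1}\big(1-t^{p^s-p^i}\big).
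$$

**Theorem 1.4.** *The ring $H^*(B\Gamma_\infty;\mathbb F_2)$ is polynomial. For odd $p$, the ring $H^*(B\Gamma_\infty;\mathbb F_p)$ is the tensor product of an exterior algebra, a truncated polynomial algebra of height $p$, and a polynomial algebra with $a_m$ generators in degree $2m$, where*
$$
\sum_{m\ge1}a_mt^m=\frac t{1-t}+\sum_{s\ge1}\frac1{\Delta_s}\Big(\frac{t^{p^s-1}}{1-t^{p^s}}-\sum_{i=1}^{s-1}t^{p^s-p^i-1}\Big).
\tag{1.1}
$$

The degrees of all other generators are then forced by the Poincaré series, which is known from [G]. For $p=2$ the first generators have degrees $2,3,4,4,5,6,6,7,7$.

Our last result concerns the lattice $H^*_{free}=H^*(B\Gamma_\infty;\mathbb Z)/\text{Torsion}$. By [GMT, Theorem 1.5] it is isomorphic to $H^*(BU)$ at odd primes but not at 2, where its structure was left open. Let $\mathbb E_1$ and $\mathbb E_2$ be the bundles of abelian and quadratic differentials, and put $\lambda_i=c_i(\mathbb E_1)$.

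**Theorem 1.5.** *The ring $H^*_{free}$ is generated by the Chern classes of $\mathbb E_1$ and $\mathbb E_2$, and its dual is a polynomial ring over $\mathbb Z$. There is an isomorphism of Hopf algebras*
$$
H^*_{free}\otimes\mathbb Z_{(2)}\cong
\mathbb Z_{(2)}[\lambda_1,\lambda_2,\dots,q_1,q_2,\dots]\big/\big(c(\mathbb E_1)c(\mathbb E_1^*)=1\big),
$$
*where $q_i$ has degree $4i$ and both sequences have the Whitney coproduct.*

**Remark 1.6.** Products are needed in Theorem 1.1, and disconnected surfaces in Corollary 1.3; see Section 4.4. We do not determine the multiplicative structure of the torsion in integral cohomology.

In outline, the proofs are as follows. Section 2 recalls the fibration built from the circle transfer $\partial$, and the results of [G], which reduce Theorem 1.2 to a statement about primitive homology classes. Section 3 shows that $\partial$ sends a branch point with monodromy $v\in V$ to multiplication by $v$ on $H_*(BV)$. The Fermat curve expresses that this is linear in $v$. In Section 4.1 we use the modular invariant theory of Madsen and Mùi to show that there are no further relations. Section 4.2 obtains the remaining classes from a cyclic cover of degree $p^2$, in the spirit of [MT]. Theorem 1.4 is proved in Section 5. Theorem 1.5 is deduced in Section 6 from the divisibility theorem of [GMT], independently of the other results.

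## 2. Homology operations and earlier results

Until the end of Section 5 the prime $p$ is fixed, and coefficients are $\mathbb F_p$ unless stated otherwise. The letter $V$ denotes an elementary abelian $p$-group.

For a connected infinite loop space $Z$ we write $P(Z)$ and $Q(Z)$ for the primitives and the indecomposables of $H_*(Z)$. We write $\mathrm{ver}$ for the Verschiebung, the dual of the $p$-th power in cohomology. The structure theory of [MM] is used freely. In particular, a decomposable primitive in a free commutative Hopf algebra is the $p$-th power of a primitive. For $p=2$, free commutative means polynomial.

### 2.1. The circle transfer

Put $X=\Omega^\infty_0\mathbb{CP}^\infty_{-1}\simeq B\Gamma_\infty^+$. The cofibre sequence of [GMT, Section 2.1], suspended once, gives a fibration of connected infinite loop spaces
$$
F=\Omega^\infty S\,\mathbb{CP}^\infty_{-1}\xrightarrow{\ \omega\ }
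T=\Omega^\infty S^\infty(S\,\mathbb{CP}^\infty_+)\xrightarrow{\ \partial\ }
B=\Omega^\infty_0S^\infty .
\tag{2.1}
$$
Here $\partial$ is the circle transfer, and $X$ is the base component of $\Omega F$. We use the same letters for the looped maps.

Let $b_j\in H_{2j+1}(T;\mathbb Z)$, $j\geq 0$, come from the generator of $H_{2j}(\mathbb{CP}^\infty;\mathbb Z)$. By [CLM, I.4], $H_*(T)$ and $H_*(B)$ are free commutative, and $P(T)$ is the free Dyer–Lashof module on the $b_j$. A free Dyer–Lashof module is one subject only to the Adem and instability relations.

A map $\xi:K\to\Omega Z$ has an adjoint $S(K_+)\to Z$, which induces
$$
\xi_\#:H_*(K)\longrightarrow H_{*+1}(Z).
$$
The values of $\xi_\#$ are primitive, and $\xi_\#$ is additive in $\xi$.

### 2.2. Operations

Let $[V]:BV\to\Omega^\infty S^\infty$ be the transfer of the universal covering. Multiplication by $[C]$ is a map $BC_+\wedge Z\to Z$, natural in the infinite loop space $Z$. We write it as $e\circ z$ in homology.

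Let $e_i\in H_i(BC)$ be the standard generator. For $p=2$ we have $[C]_*e_r=Q^r[1]$. For odd $p$, the class $[C]_*e_i$ is a unit multiple of $\beta^\epsilon Q^r[1]$ if $i=2r(p-1)-\epsilon$, and is zero otherwise. By [CLM, II.1],
$$
Q^r[1]\circ z=\sum_jQ^{r+j}P^j_*z,\qquad
\beta Q^r[1]\circ z=\sum_j\beta Q^{r+j}P^j_*z-\sum_jQ^{r+j}P^j_*\beta z .
\tag{2.2}
$$
For $p=2$ only the first formula is used, with $Sq^j_*$ in place of $P^j_*$.

By induction on $|z|$, (2.2) also expresses the Dyer–Lashof operations universally in terms of the $e\circ-$ and Steenrod operations. We call a subspace a *submodule* if it is closed under all these operations.

### 2.3. Review of results used

Let $\mathcal D=H_*(B)/\!/\partial_*$ be the Hopf algebra cokernel of $\partial_*$.

**Theorem 2.1** ([G]).

*(a) The algebra $\mathcal D$ is polynomial on generators of even degree. The Hopf kernel of $\omega_*:H_*(F)\to H_*(T)$ is an exterior algebra on the desuspension of the space $P\mathcal D$ of primitives of $\mathcal D$.*

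*(b) Let $p$ be odd. Suppose that classes $z\in H_*(X)$ suspend to a basis of $P(F)$ in degrees $>1$. Then $H_*(X)$ is free commutative on these classes together with the $\beta Q^rz$ for $|z|=2r-1$.*

*(c) For $p=2$ the map $H_*(X)\to H_*(\Omega_0T)$ is injective.*

In case (c) the algebra $H_*(X)$ is therefore polynomial, so the suspension $Q(X)\to P(F)$ is injective. For all $p$, part (a) shows that
$$
P_0:=\ker\big(\omega_*:P(F)\to P(T)\big)
\quad\text{satisfies}\quad
\dim (P_0)_{m-1}=\dim (P\mathcal D)_m .
\tag{2.3}
$$

Next let $V$ have rank $s$, and let $N_s$ be the image of $[V]_*:H_*(BV)\to H_*(\Omega^\infty S^\infty)$. By (2.2) and [CLM, I.4], $N=\bigoplus_s N_s$ is the free Dyer–Lashof module on $[1]$. Translation into $B$ maps the positive degree part of $N$ onto $Q(B)$. The kernel consists of the $p$-th powers of elements of $N$. So $Q(B)$ is graded by the *length* $s$. We write
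$$
\pi:\tilde H_*(BV)\longrightarrow N_s\longrightarrow Q(B)
$$
for the composite.

For odd $p$ the module $N$ is also graded by the number of Bocksteins, and $H_*(BV)=\Lambda(V)\otimes\Gamma(V)$ is graded by exterior degree. We call both gradings the *weight*. By (2.2) and the Nishida relations, $[V]_*$ preserves weight.

**Theorem 2.2** ([M], [Mùi]). *The map $H_*(BV)_{GL(V)}\to N_s$ is an isomorphism if $p=2$. For odd $p$ it is an isomorphism in weights $0$, $1$ and $2$.*

This is the dual form of the calculation of the image of $H^*(B\Sigma_{p^s})$ in $H^*(BV)$. We also recall the invariants from [Mùi]. For $p=2$ they form the Dickson algebra $D=\mathbb F_2[d_0,\dots,d_{s-1}]$, where
$$
\prod_{x\in V^*}(Z+x)=Z^{2^s}+\sum_{i=0}^{s-1}d_iZ^{2^i}.
\tag{2.4}
$$
For odd $p$ the invariants of weight 0 are polynomial on generators of degrees $2(p^s-p^i)$, $0\le i<s$. Those of weight 1 form a free module over them, on generators of degrees $2(p^s-p^i)-1$.

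## 3. Finite group actions on surfaces

### 3.1. The class of an action

Let $G$ be a finite abelian group and $\Sigma$ a $G$-surface. The bundle $EG\times_G\Sigma\to BG$ has a Pontryagin–Thom map
$$
\alpha_\Sigma:BG\longrightarrow\Omega^\infty\mathbb{CP}^\infty_{-1}=\Omega F .
$$
We denote its translate into $X$ by $\tilde\alpha_\Sigma$. If $\Sigma$ is connected of genus $g$, then in the stable range $\tilde\alpha_\Sigma$ induces the map $H_i(BG)\to H_i(B\Gamma_g)\cong H_i(B\Gamma_\infty)$, cf. [GMT, Section 3.2].

Disjoint union corresponds to loop sum. For the $C\times G$-surface $C\times\Sigma$ we have $\alpha_{C\times\Sigma}=[C]\cdot\alpha_\Sigma$.

Suppose that $\Sigma'$ is obtained from $\Sigma$ by replacing $G\times_H(S^0\times D^2)$ with $G\times_H(D^1\times S^1)$, where $H$ acts by rotating the disc. Then
$$
\alpha_{\Sigma'}=\alpha_\Sigma-\alpha_{G\times_HS^2}.
\tag{3.1}
$$
Indeed, $\alpha$ is defined on the cobordism category and is additive under composition [GMTW]. So the difference depends only on the pieces exchanged, and it can be read off from the case where two spheres become one.

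Now assume that $G$ acts freely outside a finite set. The *monodromy* at a branch point is the element $v\in G$ which generates the stabilizer and rotates by $2\pi/\mathrm{ord}(v)$. For $v\in G$ let
$$
y_v:BG\longrightarrow\Omega^\infty S^\infty\mathbb{CP}^\infty_+=\Omega T
$$
be the transfer, from the subgroup $\langle v\rangle$, of the line bundle on which $v$ acts by this rotation. Put $\bar y_v=y_v-y_0$. If the monodromies of $\Sigma\to\Sigma/G$ are $v_1,\dots,v_k$, then
$$
\omega\,\alpha_\Sigma=\sum_{i=1}^k\bar y_{v_i}+\chi(\Sigma/G)\,y_0 .
\tag{3.2}
$$
This is the additivity of the Becker–Gottlieb transfer over the equivariant cells of $\Sigma$, as in [GMT, Lemma 5.1]. Each branch orbit contributes $y_{v_i}$, and the free cells contribute $(\chi(\Sigma/G)-k)y_0$.

### 3.2. Fermat curves

For $v,w\in V$ let $\Phi(v,w)$ be the $V$-cover of the sphere with monodromies $v$, $w$, $-v-w$ at three points. The Fermat curve is the universal example. Thus
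$$
\Phi(v,w)\cong V'\times\Phi/K,
\tag{3.3}
$$
where $K$ is the kernel of the map $A\to V$ defined by $v$ and $w$, and $V'$ is a complement of $\langle v,w\rangle$. In particular $\Phi(0,0)=V\times S^2$. By (3.2),
$$
\omega\,\alpha_{\Phi(v,w)}=\bar y_v+\bar y_w+\bar y_{-v-w}+2y_0,
\qquad \omega\,\alpha_{\Phi(0,0)}=2y_0 .
\tag{3.4}
$$

**Lemma 3.1.** *Let $\Sigma$ be a connected $C$-surface with exactly $p$ fixed points, all of monodromy $1$. Then $\alpha_\Sigma$ is an integral combination of the $\alpha_{\Phi(v,w)}$ with $v,w\in C$.*

*Proof.* By Nielsen's classification [N], a connected $C$-surface is determined by its monodromies and the genus of its quotient. Attaching a free orbit of handles changes $\alpha$ by $-\alpha_{\Phi(0,0)}$. So we may assume that the quotient is a sphere.

For $p=2$ the surface is then $\Phi(1,1)$. For odd $p$, take $\Phi(1,1),\dots,\Phi(p-2,1)$. Join the fixed point of monodromy $-j-1$ in $\Phi(j,1)$ to the one of monodromy $j+1$ in $\Phi(j+1,1)$ by a connected sum. The result is $\Sigma$. By (3.1), each connected sum subtracts $\alpha_{\Phi(j+1,0)}$. ∎

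### 3.3. The circle transfer of a branch point

We regard $v\in V$ as an element of $H_1(BV)$, and write $va$ for the Pontryagin product with $a\in H_*(BV)$. The next lemma is a geometric form of the calculation of $\partial_*b_j$ by Mann, Miller and Miller [MMM].

**Lemma 3.2.** *There is a universal sign $\varepsilon$ such that $\partial_*(\bar y_v)_\#a=\varepsilon\,\pi(va)$ in $Q(B)$.*

*Proof.* Both sides vanish for $v=0$. Both are compatible with isomorphisms of $V$, and with replacing $V$ by $C\times V$ and applying $e\circ-$. So we may assume that $V=C$ and $v=1$.

Then $\partial y_v$ is the Pontryagin–Thom map of the circle bundle $EC\times_CS^1\to BC$ with its invariant framing. This bundle is the composite of the covering
$$
EC\times_CS^1\longrightarrow (S^1/C)\times BC
$$
and the projection onto $BC$. Up to the orientation of the circle, the covering is classified by the product of the loop $v$ with the identity of $BC$.

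The invariantly framed circle represents $(1,\eta)$ in $\pi_1^s(S^1_+)=\mathbb Z\oplus\pi_1^s$. Hence $\partial y_v=\ell+\eta\cdot[C]$, where $\ell$ is the transfer of the covering minus that of its restriction to $*\times BC$. Since $\partial y_0=\eta\cdot[C]$, we get $\partial\bar y_v=\ell$.

Modulo decomposables, a difference of two maps into $\Omega^\infty S^\infty$ induces the difference in homology. The first map in $\ell$ sends $[S^1]\times a$ to $\pm\pi(va)$. The second factors through $BC$ and so kills this class. ∎

## 4. Proof of Theorems 1.1 and 1.2

Let $\mathcal F\subset P(F)$ be spanned by the classes $(\alpha_{\Phi(v,w)})_\#a$, for all $V$, all $v,w\in V$ and all $a\in H_*(BV)$. It is a submodule, because $C\times\Phi(v,w)$ is again a surface of this kind. We shall prove that $\mathcal F=P(F)$.

### 4.1. The kernel of the circle transfer

Let $I(V)\subset H_*(BV)$ be the ideal generated by $H_1(BV)$. Let $N^+\subset N$ be the sum of the images of these ideals. It is a submodule.

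For odd $p$, $N^+$ is the part of positive weight. For $p=2$, the annihilator of $I(V)$ consists of the squares in $H^*(BV)$. By Theorem 2.2, $N^+$ is then the kernel of $\mathrm{ver}$ on $N$. In either case, a nonzero $p$-th power $z^p$ with $z\in N$ lies in $N^+$ only if $z$ does.

**Proposition 4.1.** *The kernel of $\partial_*:P(T)\to P(B)$ is $\omega_*\mathcal F$.*

*Proof.* Let $M$ be the quotient of $Q(T)$ by the image of $\omega_*\mathcal F$. We first show that $\partial_*:M\to Q(B)$ is injective, by constructing an inverse on its image.

*Step 1.* By (3.4), the class of $(\bar y_v)_\#a$ in $M$ is additive in $v$. So there is a $GL(V)$-invariant linear map
$$
h:V\otimes H_*(BV)\longrightarrow M,\qquad h(v\otimes a)=(\bar y_v)_\#a .
$$
As $V$ varies, the images span a submodule of $M$. For $V=C$ we have
$$
(\bar y_1)_\#e_{2j}=b_j-e_{2j}\circ b_0 .
\tag{4.1}
$$
The operation $e_0\circ-$ is multiplication by $p$ on primitives, hence zero. So the submodule contains $b_0$, and then every $b_j$. It is therefore all of $M$.

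*Step 2.* We claim that $h(v\otimes va)=0$. Let $v\neq 0$ and write $V=V'\times\langle v\rangle$. The map $y_v$ extends over $BV'\times BS^1$, where $va$ becomes zero. Hence
$$
h(v\otimes va)=-(y_0)_\#(va).
\tag{4.2}
$$
For odd $p$ this vanishes in $M$, by the second formula in (3.4).

Let $p=2$. We work in $C\times V$, with $u$ the generator of the new factor and $a\in H_*(BV)$. The right side of (4.2) is additive in $v$, so polarization gives
$$
h(u\otimes va)=h(v\otimes ua).
$$
The restriction of $\bar y_u$ to $V$ is $-y_0$, so the left side is $(y_0)_\#(va)$. The right side is
$$
e_1\circ z=\sum_jQ^{j+1}Sq^j_*z,\qquad z=(\bar y_v)_\#a\in P(T).
$$
A term with $2j\ge|z|$ vanishes because $z$ is primitive. A term with $2j+1<|z|$ vanishes by instability. The term with $2j+1=|z|$ is a square. So the sum is zero in $Q(T)$, and the claim follows.

For every $p$, $H_*(BV)$ is free over the exterior algebra generated by $H_1(BV)$. The kernel of $V\otimes H_*(BV)\to I(V)$ is therefore spanned by the elements $v\otimes va$. We obtain maps $h:I(V)\to M$. They commute with Steenrod operations and satisfy $h(e\times x)=e\circ h(x)$. By Lemma 3.2, $\partial_*h=\varepsilon\pi$.

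*Step 3.* We show that $h$ factors through $N^+$. Wherever this is known, (2.2) implies that $h$ commutes with the Dyer–Lashof operations.

Let $p$ be odd. In weights 1 and 2 the assertion follows from Theorem 2.2 and the invariance of $h$. In weights $\ge3$ we use induction on the length $s$.

The space $N_s$ is spanned by the elements $\beta^\epsilon Q^ry$ with $y\in N_{s-1}$. Apart from linearity, the only relations among them are instability and the Adem relations applied to elements $z\in N_{s-2}$. In weight $\ge3$, all the $y$ and $z$ that occur have positive weight. The same relations hold in $M$. By induction, the formula
$$
h'(\beta^\epsilon Q^ry)=\beta^\epsilon Q^rh(y)
$$
therefore defines a linear map on the part of $N_s$ of weight $\geq 3$. By (2.2) it satisfies $h'(e\circ y)=e\circ h(y)$. Hence $h=h'[V]_*$ in these weights, as required.

Let $p=2$, and write $H^*(BV)=\mathbb F_2[x_1,\dots,x_s]$. Compose $h$ with a linear form on $M$, and extend the result from $I(V)$ to an element $f\in H^*(BV)$. Multiplication by $v$ is dual to the derivative in the direction $v$. So the restriction of $f$ to $I(V)$ is equivalent to the 1-form $df=\sum f_k\,dx_k$, and this form is invariant. By Theorem 2.2 it suffices to find $f'\in D$ with $df'=df$.

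If $W\subset V$ is a hyperplane containing $v$, then $\bar y_v$ restricts on $W$ to $2\bar y_v$. Hence $df$ restricts to zero on every hyperplane. Substituting $Z=x_k$ in (2.4) and differentiating gives
$$
d_0\,dx_k=\sum_ix_k^{2^i}\,d(d_i).
$$
So the $d(d_i)$ are a basis for the rational 1-forms, and
$$
df=\sum_i g_i\,d(d_i),\qquad g_i=d_0^{-1}\sum_kf_kx_k^{2^i}.
$$
The $g_i$ are invariant. The sum $\sum_k f_kx_k^{2^i}$ vanishes on the hyperplane $x_1=0$, and so by invariance on every hyperplane. It is thus divisible by $d_0$, and $g_i\in D$.

The square-free monomials $m$ in the $d_i$ form a basis of the field of rational functions over its subfield of squares. Write $f=\sum_m r_m^2\,m$. Then $g_i=\sum_{d_i\mid m}r_m^2\,m/d_i$. The same monomials form a basis of $D$ over its squares, so $r_m\in D$ for all $m\neq1$. We may take $f'=\sum_{m\ne1}r_m^2\,m$.

*Step 4.* The kernel of $N^+\to Q(B)$ consists of $p$-th powers of elements of $N^+$. The $p$-th power is a Dyer–Lashof operation, and it is zero on $M$. So $h$ kills this kernel. Since $h$ is onto and $\partial_*h=\varepsilon\pi$, the map $\partial_*:M\to Q(B)$ is injective.

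Finally let $z\in P(T)$ with $\partial_*z=0$. After subtracting an element of $\omega_*\mathcal F$ we may assume that $z$ is decomposable. If it is nonzero, then $z=z_1^p$ with $z_1$ primitive. As $H_*(B)$ is free commutative, $\partial_*z_1=0$. By induction on the degree, $z_1$ lies in the submodule $\omega_*\mathcal F$, and then so does $z$. ∎

### 4.2. The classes killed by $\omega$

Let $Z$ be the mapping cone of $\partial$, and let $\phi:SF\to Z$ be the canonical map. If $u\in P_0$, then $\phi_*u$ comes from a class $w\in H_*(B)$, which is unique modulo $\partial_*\tilde H_*(T)$. Let $\psi(u)$ be the image of $w$ in $\mathcal D$. It is primitive because $\phi_*u$ is. By naturality,
$$
\psi:P_0\longrightarrow P\mathcal D
$$
commutes, up to sign, with the operations of Section 2.2.

**Lemma 4.2.** *Let $n\geq 1$ be prime to $p$. There is a class $u_n\in P_0\cap\mathcal F$ such that $\psi(u_n)=\pi(e_{2n})$ modulo decomposables and terms of length at least two.*

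*Proof.* Let $G=\mathbb Z/p^2$. Let $\Sigma$ be the $G$-cover of the sphere with $p$ branch points and monodromies $1,\dots,1,1-p$. By (3.2),
$$
\omega\,\alpha_\Sigma=(p-1)y_1+y_{1-p}+(2-p)y_0 .
$$
Add a multiple of $\alpha_{G\times S^2}$ to $\alpha_\Sigma$ so that the coefficient of $y_0$ becomes divisible by $p^2$. For $p=2$ nothing has to be added. Call the result $\xi$.

Let $e\in H_{2n-2}(BG;\mathbb Z/p^2)$ be the standard generator, and put $u=\xi_\#e$. The inverse of $1-p$ modulo $p^2$ is $1+p$. Therefore
$$
\omega_*u=\big(p-1+(1+p)^{n-1}\big)b_{n-1}=np\,b_{n-1}
\quad\text{in }H_{2n-1}(T;\mathbb Z/p^2).
$$
So the mod $p$ reduction $\bar u$ lies in $P_0$. The reduction of $e$ comes from the subgroup $C\subset G$, so $\bar u\in\mathcal F$ by Lemma 3.1.

In the chain complex of $Z$, the class $\phi_*u$ is represented by a pair $(w,\pm np\,b)$. Here $b$ is an integral cycle representing $b_{n-1}$, and $w$ is a chain in $B$ with
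$$
dw\equiv\pm np\,\partial b\pmod{p^2}.
$$
Thus $w$ defines a mod $p$ class which represents $\psi(\bar u)$, and $\beta w=\pm n\,\partial_*b_{n-1}$.

By (4.1) and Lemma 3.2, the length one component of $\partial_*b_{n-1}$ in $Q(B)$ is
$$
\pm\pi(e_{2n-1})=\pm\beta\pi(e_{2n}).
$$
The Bockstein preserves length, and it is injective on the even degree classes of length one. So the length one component of $w$ is $\pm n\,\pi(e_{2n})$. Take $u_n=\pm n^{-1}\bar u$. ∎

**Proposition 4.3.** *The space $P_0$ is contained in $\mathcal F$.*

*Proof.* Let $L\subset P\mathcal D$ be the smallest subspace which contains the $\psi(u_n)$ and is closed under $p$-th powers and the operations $e_{2j}\circ-$. Then $L\subset\psi(P_0\cap\mathcal F)$. By (2.3) it suffices to show that $L=P\mathcal D$.

The image of $P\mathcal D$ in the indecomposables $Q\mathcal D$ is killed by $\mathrm{ver}$, and a decomposable primitive is the $p$-th power of a primitive. So it is enough to show that $L$ maps onto the kernel of $\mathrm{ver}$ on $Q\mathcal D$.

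By Section 4.1, $Q\mathcal D$ is the quotient of $Q(B)$ by the image of $N^+$. It is graded by length, with finitely many lengths in each degree. By Lemma 4.2 the image of $L$ contains, modulo longer terms, all classes
$$
\pi(a\times e_{2n}),\qquad p\nmid n .
\tag{4.3}
$$
Let $f$ be a linear form on the length $s$ part of $Q\mathcal D$ which kills these classes. We must show that $f$ factors through $\mathrm{ver}$.

The annihilator of $I(V)$ is a polynomial ring $S=\mathbb F_p[x_1,\dots,x_s]$, now with generators of degree 2. The element $f\pi\in S$ is invariant. By (4.3), $x_s$ occurs in it only with exponents divisible by $p$. By symmetry, $f\pi=f_1^p$ for an invariant $f_1\in S$. By Theorem 2.2, $f_1$ is a linear form on $N_s/N^+_s$, and $f=f_1\,\mathrm{ver}$ there.

It remains to see that $f_1$ kills $p$-th powers, so that it is defined on $Q\mathcal D$. The map $\mathrm{ver}$ is onto on $N/N^+$, since $S$ has no nilpotents. For $z\in N_{s-1}$ we have
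$$
f_1\big((\mathrm{ver}\,z)^p\big)=f_1\big(\mathrm{ver}(z^p)\big)=f(z^p)=0 .
$$
This completes the proof. ∎

Propositions 4.1 and 4.3 together give
$$
\mathcal F=P(F).
\tag{4.4}
$$

### 4.3. Completion of the proofs

Let $\mathcal H\subset H_*(X)$ be the subring generated by the images of all $(\tilde\alpha_{\Phi(v,w)})_*$. It is a Hopf subalgebra. So it also contains the image of any integral combination of these maps, and of their pullbacks along homomorphisms.

The map $[C]\cdot\tilde\alpha_{\Phi(v,w)}$ is such a combination, of $\tilde\alpha_{C\times\Phi(v,w)}$ and $\tilde\alpha_{C\times S^2}$. Hence $\mathcal H$ is closed under the $e\circ-$. It is also closed under Steenrod operations, and therefore under Dyer–Lashof operations.

By (4.4), $\mathcal H$ suspends onto $P(F)$ in degrees $>1$. Theorem 2.1(b) and (c) now give
$$
\mathcal H=H_*(X).
\tag{4.5}
$$

*Proof of Theorem 1.2.* The map is onto on components, because the sphere $\Phi/A$ generates $\pi_0$. By (3.3) every $\alpha_{\Phi(v,w)}$ factors through it. Now apply (4.5). ∎

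*Proof of Theorem 1.1.* Attach $k$ free orbits of handles to $\Phi(v,w)$. For large $k$ this can be done so that the resulting $V$-surface $\Sigma_k$ is connected. Its genus tends to infinity with $k$. The action is effective, so $V$ is a subgroup of the mapping class group of $\Sigma_k$. By (3.1),
$$
\tilde\alpha_{\Phi(v,w)}=(k+1)\,\tilde\alpha_{\Sigma_k}-k\,\tilde\alpha_{\Sigma_{k+1}} .
$$
Thus in any given degree the image of $\tilde\alpha_{\Phi(v,w)}$ lies in the subring described in the theorem. Again (4.5) applies. ∎

*Proof of Corollary 1.3.* A product of classes coming from $V_i$-surfaces $\Sigma_i$ comes from the action of $\prod V_i$ on $\bigsqcup\Sigma_i$. So by (4.5) the images of the $(\tilde\alpha_\Sigma)_*$ span $H_*(X)$. The first statement is the dual of this. The second follows because $H^*(BV;\mathbb Z)$ injects into $H^*(BV;\mathbb F_p)$ in positive degrees. ∎

### 4.4. An example

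Let $p\ge5$ and $c=\kappa_1\kappa_{p+1}-\kappa_2\kappa_p$. We evaluate $c$ using (3.2) and [GMT, Theorem 3.1].

On an elementary abelian subgroup of $\Gamma_g$ of rank at least two, each $\kappa_i$ is a sum of transfers from proper subgroups, and so vanishes. On a subgroup of rank one,
$$
\kappa_i=m_ix^i,\qquad m_i=\sum_j v_j^{-i},
$$
where $x$ generates $H^2(BC)$. Since $m_i$ has period $p-1$, the class $c$ vanishes here too.

On the other hand, $m_1$ and $m_2$ can be prescribed independently. Take $C$-surfaces with $(m_1,m_2)=(1,0)$ and $(0,1)$, and let $C\times C$ act on their disjoint union. There $c=xy^{p+1}-x^py^2\neq0$. This justifies Remark 1.6.

## 5. Proof of Theorem 1.4

By Borel's theorem, $H^*(X)$ is a tensor product of monogenic algebras. By Corollary 1.3 it embeds in a product of rings $H^*(BV)$. For $p=2$ these have no nilpotents, so $H^*(X)$ is polynomial.

Let $p$ be odd. Every nilpotent element of $H^*(BV)$ has $p$-th power zero, so the same holds in $H^*(X)$. This gives the stated form of the ring. It remains to count the polynomial generators, that is, to find the Poincaré series of $H^*(X)$ modulo its nilradical.

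A class is nilpotent if and only if all its restrictions to the groups $V$ are. So by (4.5), the dual of this quotient is the Hopf subalgebra $\mathcal H_0\subset H_*(X)$ generated by the images of the weight zero parts $\Gamma(V)$ under the $\tilde\alpha_{\Phi(v,w)}$. Let $\mathcal F_0\subset P(F)$ be spanned by the $(\alpha_{\Phi(v,w)})_\#\Gamma(V)$. In degrees $>1$ it is the suspension of $\mathcal H_0$.

Grade the free module $P(T)$ by the number of Bocksteins. The maps $(y_v)_\#$ preserve this weight. So by Proposition 4.1, $\omega_*\mathcal F_0$ is the weight zero part of $\ker\partial_*$. The proof of Proposition 4.3 used only classes of weight zero and operations without Bocksteins, so $P_0\subset\mathcal F_0$. With Lemma 3.2 we obtain an exact sequence
$$
0\longrightarrow P_0\longrightarrow\mathcal F_0\longrightarrow P(T)^{(0)}\longrightarrow Q(B)^{(1)}\longrightarrow0,
\tag{5.1}
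$$
where the superscripts denote weight.

**Lemma 5.1.** *Let the classes $x_i\in\mathcal H_0$ suspend to a basis of $\mathcal F_0$ in degrees $>1$. Then $\mathcal H_0$ is the polynomial algebra on the $x_i$.*

*Proof.* Choose classes $z_j$ which suspend to a basis of a complement of $\mathcal F_0$. By Theorem 2.1(b), $H_*(X)$ is free on the $x_i$, the $z_j$, and the $\beta Q^rz_j$ with $|z_j|=2r-1$.

Let $R$ be the quotient of $H_*(\Omega_0T)$ by the ideal generated by the Bockstein-free Dyer–Lashof generators. It is free commutative on the remaining generators. By (3.4), the map $H_*(X)\to R$ kills the positive degree part of $\mathcal H_0$.

The suspension $Q(\Omega_0T)\to P(T)$ preserves weight. Its kernel has the basis $\beta Q^ry$, where $y$ runs through a basis in odd degrees and $|y|=2r-1$. By (5.1), the suspensions of the $\omega_*z_j$ are independent modulo $P(T)^{(0)}$. Hence the $z_j$ and the $\beta Q^rz_j$ map to independent indecomposables of $R$.

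It follows that $H_*(X)/\!/\mathcal H_0$ is free commutative on the $z_j$ and the $\beta Q^rz_j$. Since $H_*(X)$ is a free $\mathcal H_0$-module, a comparison of Poincaré series proves the lemma. ∎

We finish by counting the terms of (5.1), recording a class of degree $2m+1$ as $t^m$. We put $\Delta_0=1$.

The admissible Bockstein-free monomials of length $s$ on $b_j$ have series $t^{jp^s+p^s-1}/\Delta_s$. Summing over $j$ and $s$, the series of $P(T)^{(0)}$ is
$$
\sum_{s\ge0}\frac{t^{p^s-1}}{(1-t^{p^s})\Delta_s}.
$$
The weight one part of $N$ lies in odd degrees and so injects into $Q(B)$. By Theorem 2.2, the series of $Q(B)^{(1)}$ is
$$
\sum_{s\ge1}\ \sum_{i=0}^{s-1}\frac{t^{p^s-p^i-1}}{\Delta_s}.
$$
The Verschiebung is onto on $\mathcal D$, so both $\mathcal D$ and its dual are polynomial. Hence $P\mathcal D$ and $Q\mathcal D$ have the same dimensions. The space $Q\mathcal D$ has as basis the admissible Bockstein-free monomials of positive excess on $[1]$. By (2.3), the series of $P_0$ is
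$$
\sum_{s\ge1}\frac{t^{p^s-2}}{\Delta_s}.
$$
This cancels the terms with $i=0$ above. Removing the constant term from the series of $\mathcal F_0$ gives (1.1). ∎

## 6. Proof of Theorem 1.5

We work in $H^*_{free}\subset\mathbb Q[\kappa_1,\kappa_2,\dots]$, where the $\kappa_i$ are primitive. We normalize their signs by using the vertical cotangent bundle. Write $s_i=i!\,ch_i$. The Riemann–Roch theorem gives, for $i\geq 1$,
$$
s_{2i-1}(\mathbb E_1)=\pm\frac{B_i}{2i}\kappa_{2i-1},\qquad
s_{2i}(\mathbb E_1)=0,\qquad
s_i(\mathbb E_2-\mathbb E_1)=\kappa_i ,
\tag{6.1}
$$
cf. [Mu]. Here $B_1=1/6$, $B_2=1/30,\dots$ are the Bernoulli numbers. So the Chern classes of $\mathbb E_1$ and $\mathbb E_2-\mathbb E_1$ define a map of Hopf algebras
$$
\theta:H^*(BU\times BU;\mathbb Z)\longrightarrow H^*_{free}.
$$

We use the following result.

**Theorem 6.1** ([GMT]). *The maximal divisor $D_i$ of $\kappa_i$ in $H^*_{free}$ is given by $D_{2i}=2$ and $D_{2i-1}=\mathrm{den}(B_i/2i)$.*

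### 6.1. Generators

The classes $\tau_i=\kappa_i/D_i$ lie in the image of $\theta$. For odd $i$ this follows from (6.1), because the numerator and denominator of $B_i/2i$ are coprime.

For $i=2j$, note that $s_j^2-s_{2j}$ is divisible by 2 in $H^*(BU;\mathbb Z)$. So the image of $\theta$ contains $(\kappa_j^2-\kappa_{2j})/2$. Every $D_j$ is even, so by induction it also contains $\kappa_j^2/2=(D_j/2)\kappa_j\tau_j$. Hence it contains $\tau_{2j}$.

By Theorem 6.1 there are classes $t_i$ in the dual lattice $H_*^{free}$ with $\langle\tau_i,t_i\rangle=1$. Fix a prime $p$, and let $\mathcal A$ be the image of
$$
\theta^*:H_*^{free}\otimes\mathbb F_p\longrightarrow H_*(BU\times BU;\mathbb F_p).
$$
It is a Hopf subalgebra of a polynomial algebra, and so is polynomial.

Each $\tau_i$ defines a primitive linear form on $\mathcal A$ which is nonzero on $\theta^*t_i$. So the $\theta^*t_i$ are indecomposable in $\mathcal A$, and hence algebraically independent. By [MW], the polynomial algebra on them has the same Poincaré series as $H_*^{free}$. Therefore $\theta^*$ is injective, and $H_*^{free}\otimes\mathbb F_p$ is polynomial on the $t_i$.

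This holds for every $p$. So $\theta$ is onto, and $H_*^{free}=\mathbb Z[t_1,t_2,\dots]$.

### 6.2. The prime 2

Define classes $q_i$ and a series $r$ by
$$
q=1+q_1+q_2+\dots=\exp\Big(-\sum_{j\ge1}\frac{\kappa_{2j}}{2j}\Big),\qquad
r=\exp\Big(\sum_{i\text{ odd}}\frac{\kappa_i}{i}\Big).
$$
By (6.1), $c(\mathbb E_2-\mathbb E_1)=qr$. The $q_i$ have the Whitney coproduct.

For odd $i$, the number $D_i$ is divisible by 4, and $\tau_i$ is a 2-local unit times $s_i(\mathbb E_1)$. Since $4^m/m!$ is 2-integral, the coefficients of $r$ and $r^{-1}$ lie in the $\mathbb Z_{(2)}$-algebra generated by the $\lambda_i$. Hence the $q_i$ are 2-integral. By Section 6.1, they generate $H^*_{free}\otimes\mathbb Z_{(2)}$ together with the $\lambda_i$.

The relation $c(\mathbb E_1)c(\mathbb E_1^*)=1$ follows from (6.1). So the algebra in Theorem 1.5 maps onto $H^*_{free}\otimes\mathbb Z_{(2)}$.

In degree $4i$ the relation reads
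$$
\lambda_i^2=2(\lambda_{i-1}\lambda_{i+1}-\lambda_{i-2}\lambda_{i+2}+\cdots).
$$
That algebra is therefore spanned by the monomials in the $\lambda_i$ and $q_i$ which are square-free in the $\lambda_i$. Recording degree $2m$ as $t^m$, these are counted by
$$
\prod_{i\ge1}\frac{1+t^i}{1-t^{2i}}=\prod_{i\ge1}\frac1{1-t^i}.
$$
This is the Poincaré series of $H^*_{free}$, so the surjection is an isomorphism. ∎

## References

[AKU] T. Akita, N. Kawazumi, T. Uemura, *Periodic surface automorphisms and algebraic independence of Morita–Mumford classes*, J. Pure Appl. Algebra **160** (2001), 1–11.

[CLM] F. R. Cohen, T. J. Lada, J. P. May, *The homology of iterated loop spaces*, Springer LNM **533**, 1976.

[G] S. Galatius, *Mod $p$ homology of the stable mapping class group*, Topology **43** (2004), 1105–1132.

[GM] H. Glover, G. Mislin, *Torsion in the mapping class group and its cohomology*, J. Pure Appl. Algebra **44** (1987), 177–189.

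[GMT] S. Galatius, I. Madsen, U. Tillmann, *Divisibility of the stable Miller–Morita–Mumford classes*, J. Amer. Math. Soc. **19** (2006), 759–779.

[GMTW] S. Galatius, I. Madsen, U. Tillmann, M. Weiss, *The homotopy type of the cobordism category*, Acta Math. **202** (2009), 195–239.

[H] J. L. Harer, *Stability of the homology of the mapping class groups of orientable surfaces*, Ann. of Math. **121** (1985), 215–249.

[I] N. V. Ivanov, *Stabilization of the homology of Teichmüller modular groups*, Leningrad Math. J. **1** (1990), 675–691.

[M] I. Madsen, *On the action of the Dyer–Lashof algebra in $H_*(G)$*, Pacific J. Math. **60** (1975), 235–275.

[MM] J. Milnor, J. Moore, *On the structure of Hopf algebras*, Ann. of Math. **81** (1965), 211–264.

[MMM] B. M. Mann, E. Y. Miller, H. R. Miller, *$S^1$-equivariant function spaces and characteristic classes*, Trans. Amer. Math. Soc. **295** (1986), 233–256.

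[MT] I. Madsen, U. Tillmann, *The stable mapping class group and $Q(\mathbb{CP}^\infty_+)$*, Invent. Math. **145** (2001), 509–544.

[MW] I. Madsen, M. Weiss, *The stable moduli space of Riemann surfaces: Mumford's conjecture*, Ann. of Math. **165** (2007), 843–941.

[Mùi] H. Mùi, *Modular invariant theory and the cohomology algebras of symmetric groups*, J. Fac. Sci. Univ. Tokyo Sect. IA Math. **22** (1975), 319–369.

[Mu] D. Mumford, *Towards an enumerative geometry of the moduli space of curves*, in Arithmetic and Geometry II, Progr. Math. **36**, Birkhäuser (1983), 271–328.

[N] J. Nielsen, *Die Struktur periodischer Transformationen von Flächen*, Math.-fys. Medd. Danske Vid. Selsk. **15** (1937), no. 1.

[T] U. Tillmann, *On the homotopy of the stable mapping class group*, Invent. Math. **130** (1997), 257–275.
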